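\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathcal N}
\newcommand{\K}{\mathcal K}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\D}{\mathcal D}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ka}{\kappa}
\newcommand{\dl}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\ta}{\theta}
\newcommand{\les}{\lesssim}
\newcommand{\wt}{\widetilde}
\newcommand{\ft}{\widehat}
\newcommand{\jb}[1]{\langle #1\rangle}
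\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\case}[1]{\medskip\noindent$\bullet$ \textbf{#1}}

\begin{document}

\title[Gibbs measures for two-dimensional FNLS]{Invariant Gibbs measures and quasi-invariant Gaussian measures for two-dimensional fractional nonlinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the defocusing Wick-ordered cubic Schr\"odinger equation on $\T^2$ with dispersion $(-\Delta)^\al$. For every $\frac34<\al<1$, we construct global strong solutions for almost all data with respect to the Gibbs measure and prove that this measure is invariant. The underlying Gaussian measure is then quasi-invariant, with an explicit Radon-Nikodym derivative. This is the entire weakly dispersive range in which the Gibbs measure is defined as a weighted Gaussian measure. The result was previously known for $\al>\frac{29}{30}$. The proof uses no expansion of the solution. It rests on a comparison principle: as long as the linearized flow is bounded, the stationary nonlinear solution satisfies the multilinear estimates of Gaussian free waves.
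\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}
This paper concerns the statistical behavior of the defocusing cubic fractional nonlinear Schr\"odinger equation (FNLS) on $\T^2=(\R/2\pi\Z)^2$:
\begin{equation}\label{FNLS}
\begin{cases}
i\partial_tu-(-\Delta)^\al u=\wick{|u|^2u},\\
u|_{t=0}=\phi,
\end{cases}
\end{equation}
in the weakly dispersive case $\al<1$. We give $\T^2$ total measure one. The data are distributed according to the Gaussian measure $\mu$, the law of
\begin{equation}\label{series}
\phi=\sum_{n\in\Z^2}\frac{g_n}{\sqrt{\om_n}}e^{in\cdot x},\qquad \om_n=1+|n|^{2\al},
\end{equation}
where the $g_n$ are independent complex Gaussians with $\E|g_n|^2=1$. Almost surely, $\phi\in H^s$ if and only if $s<\al-1$. The data are thus distributions, lying $2-2\al$ derivatives below the scaling-critical space $H^{1-\al}$, and the nonlinearity has to be renormalized.

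Let $\pi_N$ be the projection onto the frequencies $|n|\le N$ and let $\sigma_N=\sum_{|n|\le N}\om_n^{-1}$. We approximate \eqref{FNLS} by the globally well-posed finite-dimensional system
\begin{equation}\label{TFNLS}
\begin{cases}
i\partial_tu_N-(-\Delta)^\al u_N=\pi_N(|u_N|^2u_N)-2\sigma_Nu_N,\\
u_N|_{t=0}=\pi_N\phi.
\end{cases}
\end{equation}
The renormalized mass and potential energy are
\[
m_N(\phi)=\|\pi_N\phi\|_{L^2}^2-\sigma_N,\qquad
R_N(\phi)=\frac12\int_{\T^2}\big(|\pi_N\phi|^4-4\sigma_N|\pi_N\phi|^2+2\sigma_N^2\big)dx .
\]
For $\al>\frac34$, they converge in $L^p(\mu)$, $p<\infty$, to limits $m$ and $R$, and the right-hand side of \eqref{TFNLS}, viewed as a function of $\phi$, converges in $L^p(\mu;H^{-1})$ to a limit $\wick{|\phi|^2\phi}$. The Gibbs measure is the probability measure
\[
d\rho=Z^{-1}e^{-R}d\mu .
\]
See Section \ref{SEC:Lp}. Our main result is the following.

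\begin{theorem}\label{THM:1}
Let $\frac34<\al<1$. For $\mu$-almost every $\phi$, the solutions $u_N$ of \eqref{TFNLS} converge, as $N\to\infty$ along powers of two, in $C([-T,T];H^s(\T^2))$ for all $T>0$ and $s<\al-1$. The limit $u(t)=\Phi_t(\phi)$ has the following properties.

\textup{(i)} Almost surely, $u$ solves \eqref{FNLS} on $\R\times\T^2$ in the sense of distributions, and
\[
u(t)-e^{-2itm(\phi)}e^{-it(-\Delta)^\al}\phi\in C(\R;H^\sigma(\T^2))\qquad\text{for every }\sigma<2\al-\tfrac32 .
\]

\textup{(ii)} For all $t,t'\in\R$, we have $(\Phi_t)_*\rho=\rho$, and $\Phi_{t+t'}=\Phi_t\circ\Phi_{t'}$ almost surely.
\end{theorem}

As a consequence, we can describe the transport of the Gaussian measure.

\begin{corollary}\label{COR:qi}
Let $\frac34<\al<1$ and $t\in\R$. Then $(\Phi_t)_*\mu$ and $\mu$ are mutually absolutely continuous, and
\[
\frac{d(\Phi_t)_*\mu}{d\mu}(\phi)=\exp\big(R(\Phi_{-t}(\phi))-R(\phi)\big).
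\]
The Gaussian measure $\mu_\al$, defined by \eqref{series} with $\jb n^{2\al}$ in place of $\om_n$, is also quasi-invariant.
\end{corollary}

The study of quasi-invariant Gaussian measures for Hamiltonian PDEs goes back to Tzvetkov \cite{Tz}. For FNLS on the circle, Forlano and Seong \cite{FS} covered every regularity $s>\frac12$ when $\al\ge1$, and obtained local-in-time results when $\frac12<\al<1$. They observed that invariance of the Gibbs measure gives quasi-invariance in regimes where no deterministic flow is available. Forlano and Tolomeo \cite{FTo} later reached negative regularities under strong dispersion. We are interested in the situation where the data are distributions and the dispersion is weak at the same time.

For $\al=1$, the invariance of the Gibbs measure is due to Bourgain, on $\T$ \cite{Bo94} and on $\T^2$ \cite{Bo96}. Deng, Nahmod and Yue \cite{DNY1} treated higher powers on $\T^2$ by introducing random averaging operators. On the circle, the weakly dispersive problem was studied by Sun and Tzvetkov \cite{ST1,ST2} and solved for all $\al>\frac12$ by Liang and Wang \cite{LW}. Compactness methods give weak solutions for many such models \cite{BTT}, but they give neither almost sure convergence nor a flow.

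The work closest to ours is that of Wang, Yue, Zhang and Zhao \cite{WYZZ}. Using random averaging operators, they constructed the Gibbs dynamics for \eqref{FNLS} when $\frac{29}{30}<\al<1$ (their exponent is our $2\al$). They suggested that random tensors \cite{DNY2}, combined with their counting estimates, might reach $\al>\frac79$, and they left the optimal range open. Theorem \ref{THM:1} goes beyond this value and covers every $\al<1$ for which $\rho$ is defined.

\begin{remark}
The variance of $R_N$ stays bounded if and only if $\al>\frac34$, so Theorem \ref{THM:1} has no analogue with this definition of $\rho$ for $\al\le\frac34$. For the real-valued model, the fractional $\Phi^4_2$-measure is known to become singular with respect to the Gaussian measure at this threshold \cite{HKN}. We make no claim about dynamics for such singular measures.
\end{remark}

\begin{remark}
As in \cite{Bo96}, the solution is singled out as the almost sure limit of the truncated solutions. We do not prove uniqueness among all distributional solutions.
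\end{remark}

\subsection{A Gaussian comparison principle}
We interpolate between consecutive truncations. This reduces their convergence to a linear problem: we must control the flow linearized around one stationary solution $v$, together with a source term. Both are governed by time integrals of multilinear expressions in $v$. If $v$ were a Gaussian free wave, these could be estimated by counting lattice points. But all we know about $v$ is its law at each single time.

The main new point is that this is enough, provided that the linearized flow is bounded. The highest-frequency factor of $v(t)$ equals, up to a smoother error, a multiple of the gradient of the Hamiltonian at $v(t)$. We integrate by parts under the Gibbs measure \emph{at time $t$}. The derivative then reaches the other factors, at all times, through the linearized flow. The outcome is that one factor $v$ may be replaced by an independent Gaussian free wave (Proposition \ref{PROP:comp}). Conversely, the resulting estimates bound the linearized flow on a longer time interval. This closes a bootstrap in finitely many steps.

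A second ingredient is Lemma \ref{LEM:four}. The source term requires resonances to be counted only on average over all four frequencies. We obtain the required count from $\ell^2$-decoupling \cite{BoDe}, applied away from time zero.

Several of the tools are classical. The integration by parts is the one behind the fluctuation-dissipation relation \cite{Kubo}. We use it as in Stein's method \cite{NP} and in the standard proof of the noncommutative Khintchine inequality \cite{vH}. That inequality has been applied to random tensors in \cite{Kan} and to linear Schr\"odinger equations with random potentials in \cite{BDH}. Controlling approximate flows through the linearization along measure-preserving trajectories is in the spirit of \cite{AF}. The passage from short to long times is Bourgain's invariant measure argument \cite{Bo94}.

\subsection{Organization of the paper}
Section \ref{SEC:not} fixes notation and proves the counting estimates. In Section \ref{SEC:main}, we derive Theorem \ref{THM:1} and Corollary \ref{COR:qi} from three statements. These are an energy estimate for the linearized equation, proved in Section \ref{SEC:energy}; the multilinear estimates along the nonlinear flow, proved in Section \ref{SEC:comp}; and bounds on the measures, proved in Section \ref{SEC:Lp}.

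\section{Notations and preliminary estimates}\label{SEC:not}

\subsection{Notations}
We put
\[
\be=2\al\in(\tfrac32,2),\qquad \ka=2-\be\in(0,\tfrac12),\qquad \dl_0=\tfrac12-\ka=2\al-\tfrac32>0 .
\]
The letters $L,M,N$ denote dyadic numbers $\ge1$. We set $P_M=\pi_M-\pi_{M/2}$, with $\pi_{1/2}=0$. We regard $E_N=\pi_NL^2$ as a real Hilbert space with $\jb{f,g}=\operatorname{Re}\int f\bar g$. We write $\om$ for the function $1+|\cdot|^\be$ and for the corresponding Fourier multiplier, and $S(t)=e^{-it\om}$. For a function $f(t)$ and a real-linear operator $F(t)$, we write
\[
\wt f(t)=S(-t)f(t),\qquad \wt F(t)=S(-t)F(t)S(t).
\]

Let $\N(y)=(|y|^2-2\|y\|_{L^2}^2)y$. Then $\N(y)=\N^\circ(y,y,y)-\N^{\rm d}(y)$, where $\N^{\rm d}(y)$ has Fourier coefficients $|\ft y(n)|^2\ft y(n)$ and
\[
\N^\circ(y_1,y_2,y_3)=\sum_{n_2\ne n_1,n_3}\ft y_1(n_1)\overline{\ft y_2(n_2)}\ft y_3(n_3)e^{i(n_1-n_2+n_3)\cdot x}.
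\]
Restoring the excluded terms, we see that for each $i$,
\begin{equation}\label{crude}
\|\N^\circ(y_1,y_2,y_3)\|_{L^2}\le4\|y_i\|_{L^2}\prod_{j\ne i}\|y_j\|_{L^\infty}.
\end{equation}
We write $\N^\circ\{y_1,y_2,y_3\}$ when the three arguments are inserted in an arbitrary fixed order.

It is convenient to describe interactions symmetrically. Fix signs $\iota_1,\dots,\iota_4$ with sum zero. A \emph{quadruple} is a family $p_1,\dots,p_4\in\Z^2$ with sum zero, and its phase is $\Omega=\sum\iota_j\om(p_j)$. It is \emph{unpaired} if $p_i+p_j\neq0$ whenever $\iota_i\ne\iota_j$. With $p_j=\iota_jn_j$, the form $\jb{\N^\circ(y_1,y_2,y_3),y_4}$ is a sum over the unpaired quadruples, and its four slots play symmetric roles up to complex conjugation.

Let $X\ge0$ be random and $B>0$ deterministic, both depending on $N$ and possibly on other parameters. We write
\[
X\prec B\quad\text{if}\quad\|X\|_{L^p}\le C_{p,\eps}N^\eps B\ \text{ for all }p<\infty,\ \eps>0,
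\]
uniformly in the parameters. An event holds \emph{with overwhelming probability} if its complement has probability $O_A(N^{-A})$ for every $A$. If $X\prec B$, then $X\le N^\eps B$ with overwhelming probability, for each $\eps>0$. The relation $\prec$ is preserved by taking maxima of $N^{O(1)}$ variables.

\subsection{Function spaces}
Let $\mathcal C$ be the set of functions $t\mapsto\cos(\tau t+\vartheta)$, $\tau,\vartheta\in\R$. For a function $G$ on an interval $I$ with values in a finite-dimensional real normed space, we set
\[
[G]_I=\sup_{c\in\mathcal C,\ J\subset I}\Big\|\int_Jc(t)G(t)dt\Big\|,
\]
where $J$ ranges over intervals. This quantity is monotone and subadditive in $I$. We let $\|G\|_{A(I)}$ be the infimum of $\int\|G_\lambda\|d\lambda$ over all representations $G(t)=\int c_\lambda(t)G_\lambda\,d\lambda$ on $I$ with $c_\lambda\in\mathcal C$. For $2\le q<\infty$, we let $\|G\|_{Y^q(I)}$ be the $L^q(\R)$-norm of the time Fourier transform of $\mathbf 1_IG$. Operators carry the operator norm.

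\begin{lemma}\label{LEM:spaces}
Let $|I|\le1$ and $t_0,t,t'\in I$.

\textup{(i)} $\|w\|_{L^\infty_I}\le\|w\|_{A(I)}$. For any bilinear product of norm at most one, $[Gw]_I\le[G]_I\|w\|_{A(I)}$ and $\|Gw\|_{Y^q(I)}\les\|G\|_{Y^q(I)}\|w\|_{A(I)}$.

\textup{(ii)} For Hilbert-valued $G$, we have $\|G\|_{Y^q(I)}\les[G]_I^{1-2/q}\|G\|_{L^2_I}^{2/q}\les\|G\|_{L^2_I}$. The same holds for operator-valued $G$ if the Hilbert-Schmidt norm is used in $L^2_I$.

\textup{(iii)} $\big\|\int_{t_0}^{\,\cdot}G\big\|_{A(I)}\les|I|^{1/q}\|G\|_{Y^q(I)}$ and $\big\|\int_{t'}^tG\big\|\les|t-t'|^{1/q}\|G\|_{Y^q(I)}$.
\end{lemma}

\begin{proof}
A product of two elements of $\mathcal C$ is an average of two elements of $\mathcal C$, and multiplication by a cosine translates Fourier transforms. This gives (i). Part (ii) follows by interpolating between $L^\infty_\tau$ and Plancherel's theorem. For (iii), write
\[
\int_{t_0}^tG=\frac1{2\pi}\int\ft{\mathbf 1_IG}(\tau)\frac{e^{i\tau t}-e^{i\tau t_0}}{i\tau}d\tau .
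\]
The fraction is $O(\min(|t-t_0|,|\tau|^{-1}))$. It also equals $(t-t_0)\int_0^1e^{i\tau(t_0+r(t-t_0))}dr$, and $\|t-t_0\|_{A(I)}\les|I|$ by scaling. Hence its $A(I)$-norm is $O(\min(|I|,|\tau|^{-1}))$. Now apply H\"older's inequality in $\tau$.
\end{proof}

\subsection{Preliminary estimates}
We use the following standard facts.

\smallskip\noindent
(G1) Hilbert-valued polynomials of bounded degree in Gaussian variables have comparable $L^p$-norms for all $2\le p<\infty$.

\smallskip\noindent
(G2) If $\xi,\xi'$ are centered Gaussian vectors with $\operatorname{Cov}\xi\le\operatorname{Cov}\xi'$, then $\E F(\xi)\le\E F(\xi')$ for convex $F$.

\smallskip\noindent
(G3) The noncommutative Khintchine inequality \cite{LP,vH}: for matrices $A_k$ of size at most $d$, with $d\ge2$, and independent standard Gaussians $g_k$,
\[
\Big\|\,\big\|\textstyle\sum g_kA_k\big\|\,\Big\|_{L^p}\les_p(\log d)^{1/2}\max\Big(\big\|\sum A_k^*A_k\big\|,\big\|\sum A_kA_k^*\big\|\Big)^{1/2}.
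\]
Applying it twice \cite{HP} gives the following. Let $g,g'$ be independent, and let all indices take at most $d$ values. Then the operator norm of the matrix $\big(\sum_{k,l}h_{xykl}g_kg'_l\big)_{x,y}$ is bounded in $L^p$ by
\begin{equation}\label{NCK2}
C_p\log d\cdot\max\big(\|h\|_{x\to ykl},\|h\|_{xkl\to y},\|h\|_{xk\to yl},\|h\|_{xl\to yk}\big).
\end{equation}
Here $\|h\|_{a\to b}$ is the norm of $h$ as an operator from $\ell^2_a$ to $\ell^2_b$.

\smallskip\noindent
(G4) The large sieve inequality: if every unit interval contains at most $D$ of the real numbers $\tau_k$, and $|J|\le1$, then $\sum_k|\int_Je^{it\tau_k}b(t)dt|^2\les D\|b\|_{L^2_J}^2$.

\subsection{Counting estimates}
All bounds below are uniform in $\tau\in\R$.

\begin{lemma}\label{LEM:two}
Let $K,\lambda\ge1$ and $r\in\Z^2$, with $r\ne0$ if the sign below is negative. Then
\[
\#\{p\in\Z^2:|p|\le K,\ |\om(p)\pm\om(r-p)-\tau|\le\lambda\}\les K+\lambda K\frac{(K+|r|)^\ka}{\jb r}.
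\]
In particular, for $\lambda=1$, this number is $\les K+K^{1+\ka}\jb r^{-1}$.
\end{lemma}

\begin{proof}
Let $\psi(p)=\om(p)\pm\om(r-p)$ for $p\in\R^2$. Since $1<\be<2$, we have
\[
(\nabla\om(x)-\nabla\om(y))\cdot(x-y)\gtrsim\frac{|x-y|^2}{(|x|+|y|)^\ka},\qquad|\nabla\om(x)-\nabla\om(y)|\les\frac{|x-y|}{(|x|+|y|)^\ka}.
\]

\case{Case 1:} the sign is negative, or $|r|\gg K$.
By dyadic summation, it is enough to count in a ball $|p|\le K'$ with $1\le K'\les|r|$, or in a shell $|p|\sim K'\gg|r|$. Put $g=|r|(K'+|r|)^{-\ka}$. Near this region, $|\nabla\psi|\les g$. On the ball $|p|\les K'$, the derivative of $\psi$ in one of the directions $\pm r$ is $\gtrsim g$. The unit squares centered at the counted points thus lie in $\{|p|\les K',\ |\psi-\tau|\le\lambda+Cg\}$. By Fubini's theorem, this set has area $\les K'(1+\lambda/g)$.

\case{Case 2:} the sign is positive and $|r|\les K$.
Now $\psi$ is convex. The set in question is a difference of two nested convex subsets of $\{|p|\le K\}$, so the number of lattice points in it is its area plus $O(K)$. In polar coordinates around $r/2$, we have $\partial_\varrho\psi\gtrsim\varrho K^{-\ka}$. Hence the area is $\les\lambda K^\ka$, which suffices.
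\end{proof}

Let $M_1\ge M_2$, and fix one of $p_3,p_4$. We apply Lemma \ref{LEM:two} to $p_1$ and then sum over $p_2$. The number of unpaired quadruples with $|p_1|\le M_1$, $|p_2|\le M_2$ and $|\Omega-\tau|\le1$ is then at most a constant times
\begin{equation}\label{three}
M_1M_2^2+M_1^{1+\ka}M_2\les M_1^{-2\dl_0}(M_1M_2)^\be .
\end{equation}
When all four frequencies vary, we need a better bound than the one obtained by summing \eqref{three}.

\begin{lemma}\label{LEM:four}
Let $L_1\sim L_2\ge L_3\ge L_4$. For every $\eps>0$, the number of unpaired quadruples with $\jb{p_j}\sim L_j$ and $|\Omega-\tau|\le1$ is
$\les_\eps L_1^{\eps-2\dl_0}(L_1L_3L_4)^\be$.
\end{lemma}

\begin{proof}
Call this number $\Gamma$. Summing \eqref{three} over $p_4$ gives
\begin{equation}\label{four1}
\Gamma\les L_1L_3^2L_4^2+L_1^{1+\ka}L_3L_4^2 .
\end{equation}
We will also prove that
\begin{equation}\label{four2}
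\Gamma\les L_1^\eps\big(L_1^2L_3L_4+L_1^{1+\ka}L_3L_4^2\big).
\end{equation}
Divide both bounds by $(L_1L_3L_4)^\be$. The common second term becomes $L_1^{2\ka-1}L_3^{\ka-1}L_4^\ka\le L_1^{2\ka-1}$. The first terms become $L_1^{\ka-1}(L_3L_4)^\ka$ and $L_1^\ka(L_3L_4)^{\ka-1}$. The smaller of these is at most $L_1^{2\ka-1}$, as one sees by comparing $L_3L_4$ with $L_1$. Since $2\ka-1=-2\dl_0$, the lemma follows.

To prove \eqref{four2}, let $K_L(t,x)=\sum_n\psi_L(n)e^{i(n\cdot x-t\om_n)}$. Here $\psi_L\geq0$ is a smooth even bump equal to $1$ on the dyadic region. For large $L$, we take $\psi_L=\psi(\cdot/L)$ with $\psi$ supported in an annulus. Choose an even $\varphi\in C_c^\infty((-1,1))$ with $\ft\varphi\ge0$ and $\ft\varphi\ge1$ on $[-1,1]$. Then
\begin{equation}\label{four3}
\Gamma\le\int_\R\varphi(t)e^{it\tau}\int_{\T^2}\prod_{j=1}^4K_{L_j}^{\iota_j}\,dx\,dt,
\end{equation}
where $K^+=K$ and $K^-=\overline K$. We split the time integral smoothly at $|t|\sim t_0:=L_1^{\ka-1}$.

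\case{Case 1:} $|t|\les t_0$.
This part is bounded by $t_0\sum\jb{t_0(\Omega-\tau)}^{-2}$, where the sum is over all quadruples with $|p_j|\les L_j$. Fix $p_3,p_4$, and put $r=-p_3-p_4$. By Lemma \ref{LEM:two} with $\lambda=t_0^{-1}$, the sum over $p_1$ is $\les L_1^2\jb r^{-1}$. This bound is trivially true for $r=0$ as well. The total is therefore $\les L_1^{1+\ka}L_3L_4^2$. Taking four equal scales, the same computation shows that
\begin{equation}\label{four4}
\int_{|t|\les L^{\ka-1}}\|K_L(t)\|_{L^4}^4dt\les L^{4+\ka}.
\end{equation}

\case{Case 2:} $|t|\sim T$, with $t_0\les T\le1$ dyadic.
We claim that
\begin{equation}\label{four5}
\int_{|t|\sim T}\|K_L(t)\|_{L^4}^4dt\les L^{4+\eps}T\qquad\text{if }L^{\ka-1}\les T\le1 .
\end{equation}
By \eqref{four4}, \eqref{four5} and $\ka<1-\ka$, the left-hand side is then $\les L^{4+\eps}T^{-1}$ for every $T\le1$. We use \eqref{four5} for $L_1,L_2$ and the latter bound for $L_3,L_4$. By H\"older's inequality, each $T$ contributes $\les L_1^{2+\eps}L_3L_4$ to \eqref{four3}. This gives \eqref{four2}.

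It remains to prove \eqref{four5}, and we may assume that $L$ is large. Let $\ell=cL^\ka/T$, with $c$ so small that $\ell\ll L$, and let $h=L^\ka\ell^{-2}$. Then $h/T\les L^{-\ka}$. Decompose $K_L=\sum_QK_Q$ smoothly into $O((L/\ell)^2)$ frequency squares of side $\ell$.

Let $\eta_h(t)=\eta((t-t_1)/h)$, where $|t_1|\sim T$ and $\eta$ is a Schwartz function with compactly supported Fourier transform and $|\eta|\ge1$ on $[-1,1]$. Rescale frequencies by $L$. The space-time spectrum of $\eta_hK_L$ then lies within $O((\ell/L)^2)$ of a fixed compact surface in $\R^3$ with definite second fundamental form. The $\ell^2$-decoupling theorem \cite[Theorem 1.1]{BoDe} states that the $L^4$-norm of a function with spectrum in the $\varsigma$-neighborhood of such a surface is at most $C_\eps\varsigma^{-\eps}$ times the $\ell^2$-sum of the $L^4$-norms of its pieces on caps of diameter $\varsigma^{1/2}$. We apply it with a spatial cutoff whose width tends to infinity, and obtain
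\[
\|\eta_hK_L\|_{L^4(\R\times\T^2)}\les L^\eps\Big(\sum_Q\|\eta_hK_Q\|_{L^4(\R\times\T^2)}^2\Big)^{1/2}.
\]

By Poisson summation, $K_Q(t,x)$ is a sum over $y\in x+2\pi\Z^2$ of oscillatory integrals over $Q$. Let $\xi_Q$ be the center of $Q$, and rescale $Q$ to unit size. For $|t|\sim T$, the phase becomes $\ell$ times a function with uniformly definite Hessian and bounded higher derivatives, because $T\ell^2L^{-\ka}\sim\ell$. By stationary and non-stationary phase, each integral is $O(\ell\jb{y-t\nabla\om(\xi_Q)}^{-3})$. Thus $|K_Q|\les\ell$ for $|t|\sim T$. For other $t$, the weight $\eta_h$ is negligible, since $h/T\les L^{-\ka}$. Hence $\|\eta_hK_L\|_{L^4}\les L^{1+\eps}h^{1/4}$. Summing fourth powers over $O(T/h)$ values of $t_1$ gives \eqref{four5}.
\end{proof}

\section{Proof of Theorem \ref{THM:1}}\label{SEC:main}

\subsection{Interpolation between truncated dynamics}
Let $\N_N(v)=\pi_N\N(\pi_Nv)$. For $N\ge2$ and $0\le\ta\le1$, set $\N_{N,\ta}=(1-\ta)\N_{N/2}+\ta\N_N$, and let $v^{N,\ta}$ solve
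\begin{equation}\label{interp}
i\partial_tv=\om v+\N_{N,\ta}(v),\qquad v|_{t=0}=\phi .
\end{equation}
The frequencies above $N$ evolve linearly. We write $v^N$ for the solution with nonlinearity $\N_N$. Thus $v^{N,0}=v^{N/2}$ and $v^{N,1}=v^N$. A direct computation gives
\begin{equation}\label{gauge}
u_N(t)=e^{it(1-2m_N(\phi))}\pi_Nv^N(t).
\end{equation}

Put $W_N=R_N-m_N^2=\frac12\|\pi_Nv\|_{L^4}^4-\|\pi_Nv\|_{L^2}^4$ and $W_{N,\ta}=(1-\ta)W_{N/2}+\ta W_N$. On $E_N$, the system \eqref{interp} is Hamiltonian, with energy $\jb{\om v,v}+W_{N,\ta}$, and it conserves $m_N$. By Liouville's theorem, it preserves the probability measure
\[
d\nu_{N,\ta}=Z_{N,\ta}^{-1}e^{-W_{N,\ta}-2m_N^2}d\mu .
\]
We also introduce the probability measures $d\nu\propto e^{-R-m^2}d\mu$ and $d\rho_N\propto e^{-R_N}d\mu$, and the field
\begin{equation}\label{zeta}
\zeta(v)=\om^{-1}\big(\N_{N,\ta}(v)+4m_N(v)\pi_Nv\big).
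\end{equation}
The next proposition is proved in Section \ref{SEC:Lp}.

\begin{proposition}\label{PROP:meas}
\textup{(i)} The functions $m_N$, $R_N$ and $\mathcal F_N:=\N_N+2m_N\pi_N$ converge in every $L^p(\mu)$, $p<\infty$, at a rate $N^{-c}$ with $c>0$. The last one takes values in $H^{-1}$.

\textup{(ii)} The densities of $\rho_N$ and $\nu_{N,\ta}$ with respect to $\mu$ are uniformly bounded in $L^2(\mu)$, and $\rho_N\to\rho$ in total variation. For every measurable set $\mathcal E$ and every $A$,
\begin{equation}\label{compare}
\nu_{N,\ta}(\mathcal E)\les\nu(\mathcal E)+O_A(N^{-A}),\qquad\nu(\mathcal E)\les\nu_{N,\ta}(\mathcal E)+O_A(N^{-A}).
\end{equation}

\textup{(iii)} Let $\phi$ have law $\nu_{N,\ta}$, and let $v=v^{N,\ta}$. For $M\le N$ and each $t$,
\[
\max_{\jb n\sim M}|\ft v(t,n)|\prec M^{-\be/2},\quad\|P_Mv(t)\|_{L^\infty}\prec M^{\ka/2},\quad\|P_M\zeta(v(t))\|_{L^\infty}\prec M^{3\ka/2-\be}.
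\]
Moreover, $\|v\|_{C^{1/2}([0,T_0];H^{-2})}\prec1$ for each fixed $T_0$.
\end{proposition}

We decompose the linearized nonlinearity according to the frequency of $v$. Set
\[
F_M(v)=D\N(\pi_Mv)-D\N(\pi_{M/2}v).
\]
On $E_N$, the operator $D\N_{N,\ta}(v)$ is a convex combination of
\begin{equation}\label{DN}
\sum_{M\le N'}\pi_{N'}F_M(v)\pi_{N'},\qquad N'\in\{N/2,N\}.
\end{equation}
The following estimates are the core of the paper. They are proved in Section \ref{SEC:comp}.

\begin{proposition}\label{PROP:key}
Fix $T_0\ge1$. Let $\phi$ have law $\nu_{N,\ta}$, and let $v=v^{N,\ta}$ and $f=(\N_N-\N_{N/2})(v)$. Then, uniformly in $\ta$ and $M\le N$,
\[
[\pi_N\wt{F_M(v)}\pi_N]_{[0,T_0]}\prec M^{-\dl_0},\qquad[\wt f\,]_{[0,T_0]}\prec N^{-\dl_0},
\]
where the norms are taken in $L^2\to L^2$ and in $L^2$, respectively.
\end{proposition}

Fix $0<\dl<\dl_0$. We choose integers $q,b,a$ and a number $\eps$ such that
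\begin{equation}\label{par}
q\ge\max\Big(\frac{52}\dl,\frac{13}{\dl_0-\dl}\Big),\qquad b=14q,\qquad\eps=\frac\dl{8b},\qquad a\ge\frac7\eps .
\end{equation}
With $L_M=\min(M^a,N)$, we define
\[
\K_I^N(v)=\max\Big\{1,\ \|v\|_{C^{1/4}(I;H^{-2})}^2,\ \max_{M\le N}M^\dl[\pi_{L_M}\wt{F_M(v)}\pi_{L_M}]_I\Big\}.
\]
The third ingredient is deterministic, and is proved in Section \ref{SEC:energy}.

\begin{lemma}\label{LEM:energy}
There are $c_0\in(0,1)$ and $C>0$, independent of $N$ and $\ta$, with the following property. Suppose that $|I|^{1/q}\K_I^N(v)\le c_0$ and $t_0\in I$. If $w,f$ take values in $E_N$, $f\in L^2_I$, and
\[
i\partial_tw=\om w+D\N_{N,\ta}(v)w+f,
\]
then $\|w\|_{L^\infty_IL^2}\le2\|w(t_0)\|_{L^2}+CN^\eps\|\wt f\|_{Y^q(I;L^2)}$.
\end{lemma}

\subsection{Comparison of consecutive truncations}
Fix $T_0\ge1$. Let $0<\eps_0\le\frac1{4q}$ be sufficiently small in terms of the parameters \eqref{par}, and let $h=N^{-5}$. We let $\Sigma_N$ be the set of $\phi$ such that $\|\pi_N\phi\|_{L^2}\le N$ and such that, for all $\ta\in h\Z\cap[0,1]$ and $M\le N$, the solution $v=v^{N,\ta}$ satisfies
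\begin{equation}\label{event}
\begin{gathered}
\|v\|_{C^{1/2}([0,T_0];H^{-2})}\le N^{\eps_0},\qquad[\pi_N\wt{F_M(v)}\pi_N]_{[0,T_0]}\le N^{\eps_0}M^{-\dl_0},\\
[S(-t)(\N_N-\N_{N/2})(v)]_{[0,T_0]}\le N^{\eps_0-\dl_0}.
\end{gathered}
\end{equation}
By Propositions \ref{PROP:meas} and \ref{PROP:key} and a union bound,
\begin{equation}\label{eventprob}
\nu(\Sigma_N^c)=O_A(N^{-A})\qquad\text{for every }A .
\end{equation}
We say that an interval $I$ is \emph{$N$-good} if $|I|^{1/q}(\K_I^N(v^N)+1)\le c_0$.

\begin{lemma}\label{LEM:step}
Let $N$ be large and $\phi\in\Sigma_N$. Suppose that $[0,T]\subset[0,T_0]$ is a union of $k\le\sqrt{\log N}$ consecutive $\frac N2$-good intervals. Then
\[
\|v^N-v^{N/2}\|_{L^\infty([0,T];L^2)}\le N^{-\dl},
\]
and $\K_I^N(v^N)\le\K_I^{N/2}(v^{N/2})+N^{-\dl/4}$ for each of these intervals $I$.
\end{lemma}

\begin{proof}
We first show that, for $v=v^{N,\ta}$ with $\ta\in h\Z\cap[0,1]$,
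\begin{equation}\label{transfer}
\|v-v^{N/2}\|_{L^\infty_IL^2}\le N^{-\dl}\quad\Longrightarrow\quad\K_I^N(v)\le\K_I^{N/2}(v^{N/2})+N^{-\dl/4}.
\end{equation}
Both solutions satisfy \eqref{event}. By interpolation, their difference is $O(N^{(\eps_0-\dl)/2})$ in $C^{1/4}(I;H^{-2})$. This handles the H\"older norm. Let $c_1=\eps_0/(\dl_0-\dl)$. By \eqref{event}, the terms of $\K_I^N(v)$ with $M\ge N^{c_1}$ are at most $1$. For $M<N^{c_1}$, we have $M^a\le N/2$, so the same projection occurs in $\K_I^N$ and in $\K_I^{N/2}$. For such $M$, Bernstein's inequality gives
\[
M^\dl\|F_M(v)-F_M(v^{N/2})\|_{L^2\to L^2}\les M^5N^{\eps_0-\dl}\le N^{-\dl/2}.
\]
This proves \eqref{transfer}.

We now prove, by induction on $\ta\in h\Z\cap[0,1]$, that $\|v^{N,\ta}-v^{N/2}\|_{L^\infty([0,T];L^2)}\le\ta N^{-\dl}$. Assume that this holds for some $\ta<1$. Put $v=v^{N,\ta}$ and $w=v^{N,\ta+h}-v$. By \eqref{transfer}, Lemma \ref{LEM:energy} applies to $v$ on each of the $k$ intervals and on their subintervals. The function $w$ takes values in $E_N$, vanishes at $t=0$, and solves
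\[
i\partial_tw=\om w+D\N_{N,\ta}(v)w+hf+\mathrm{Err},\qquad f=(\N_N-\N_{N/2})(v).
\]
The mass on $E_N$ is conserved and at most $N^2$. Bernstein's inequality therefore gives $\|f\|_{L^2}\les N^5$. It also gives $\|\mathrm{Err}\|_{L^2}\les N^4h^2=hN^{-1}$ as long as $\|w\|_{L^2}\le h$. By Lemma \ref{LEM:spaces}(ii) and \eqref{event}, $\|\wt f\|_{Y^q}\les N^{\eps_0-\dl_0+11/q}$ on each subinterval. Hence, as long as $\|w\|_{L^2}\le h$, we have
\[
\|w(t)\|_{L^2}\le C2^khN^\eps\big(N^{\eps_0-\dl_0+11/q}+N^{-1}\big)\le hN^{-\dl}
\]
by \eqref{par}. By continuity, this bound holds on all of $[0,T]$, which completes the induction. Taking $\ta=1$ and using \eqref{transfer} once more, we obtain the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{THM:1} and Corollary \ref{COR:qi}}

\case{Step 1:} short intervals are good.
Let $T>0$ be small, and let $N_0\sim T^{-1}$ be dyadic. Suppose that $\phi\in\Sigma_N$ for all $N\ge N_0$. By \eqref{event}, $\K^{N_0}_{[0,T]}(v^{N_0})\les T^{-2\eps_0}$. We apply Lemma \ref{LEM:step} with $k=1$ to $N=2N_0,4N_0,\dots$ in turn. The increments $N^{-\dl/4}$ are summable, and $2\eps_0<1/q$. It follows inductively that $\K_{[0,T]}^N(v^N)\les T^{-2\eps_0}$ and that $[0,T]$ is $N$-good, for every $N\ge N_0$. By \eqref{eventprob} and \eqref{compare}, we conclude that
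\begin{equation}\label{local}
\nu_{N,1}\big([0,T]\text{ is not $N$-good}\big)=O_A(T^A)\qquad\text{uniformly in }N\ge N_0 .
\end{equation}

\case{Step 2:} convergence.
Divide $[0,T_0]$ into $k=\lfloor\sqrt{\log N}\rfloor$ equal intervals $I$. Under $\nu_{N/2,1}$, the variables $\K_I^{N/2}(v^{N/2})$ all have the same law. Indeed, $v^{N/2}$ is stationary, and a time translation conjugates $\wt F_M$ by a unitary Fourier multiplier. By \eqref{local} and \eqref{compare}, all $k$ intervals are $\frac N2$-good outside a set of $\nu$-measure $O_A((\log N)^{-A})$. This bound and \eqref{eventprob} are summable over dyadic $N$.

The measures $\nu$ and $\mu$ are equivalent. By the Borel-Cantelli lemma and Lemma \ref{LEM:step}, for $\mu$-almost every $\phi$,
\[
\|v^N-v^{N/2}\|_{L^\infty([0,T_0];L^2)}\le N^{-\dl}\qquad\text{for all large }N .
\]
Negative times follow from the symmetry $v(t)\mapsto\overline{v(-t)}$. The difference $v^N-v^{N/2}$ lies in $E_N$, and both $T_0$ and $\dl<\dl_0$ are arbitrary. Hence $v^N-S(t)\phi$ converges almost surely in $C([-T,T];H^\sigma)$ for all $T$ and all $\sigma<\dl_0$. Also, $m_N\to m$ almost surely along dyadic $N$, by Proposition \ref{PROP:meas}(i). In view of \eqref{gauge}, this proves the convergence of $u_N$ and the regularity statement in (i).

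\case{Step 3:} invariance and the flow property.
Let $\Phi_t^N(\phi)=e^{it(1-2m_N(\phi))}v^N(t)$. This is a flow. It acts on $E_N$ by \eqref{TFNLS}, and it rotates the remaining Fourier coefficients by angles that depend only on $\pi_N\phi$. Hence it preserves $\rho_N$. Fix $s<\al-1$. We have $\Phi_t^N\to\Phi_t$ almost surely in $H^s$, and $\rho_N\to\rho$ in total variation. Testing against bounded continuous functions gives $(\Phi_t)_*\rho=\rho$.

By Lusin's theorem and these two invariance properties, $G\circ\Phi_{t'}^N\to G\circ\Phi_{t'}$ in $\rho$-measure for every measurable $G:H^s\to H^s$. We take $G=\Phi_t$. Invariance also shows that $(\Phi_t^N-\Phi_t)\circ\Phi_{t'}^N\to0$ in measure. We may therefore pass to the limit in $\Phi_{t+t'}^N=\Phi_t^N\circ\Phi_{t'}^N$. This proves (ii).

\case{Step 4:} the equation.
The right-hand side of \eqref{TFNLS} is $\mathcal F_N(\Phi_t^N\phi)$. Let $\mathcal F=\lim\mathcal F_N$ be the Wick nonlinearity. For $K\le N$, invariance and Proposition \ref{PROP:meas} give
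\[
\E_{\rho_N}\int_{-T}^T\|(\mathcal F_N-\mathcal F_K)(\Phi_t^N\phi)\|_{H^{-1}}dt+\E_\rho\int_{-T}^T\|(\mathcal F-\mathcal F_K)(\Phi_t\phi)\|_{H^{-1}}dt\les TK^{-c}.
\]
Each $\mathcal F_K$ is continuous on $H^s$. Hence $\mathcal F_N(\Phi_t^N\phi)\to\mathcal F(\Phi_t\phi)$ in $L^1([-T,T];H^{-1})$, in $\rho$-measure. Passing to the limit in \eqref{TFNLS} completes the proof of Theorem \ref{THM:1}.

\medskip
Finally, $d\mu=Ze^Rd\rho$, so (ii) gives $d(\Phi_t)_*\mu=Ze^{R\circ\Phi_{-t}}d\rho$. This is the formula in Corollary \ref{COR:qi}. Since $\sum_n(\jb n^{2\al}\om_n^{-1}-1)^2<\infty$, Kakutani's theorem shows that $\mu_\al$ is equivalent to $\mu$. The corollary follows. \qed

\section{The energy estimate for the linearized equation}\label{SEC:energy}

In this section, we prove Lemma \ref{LEM:energy}. The quantity $\K=\K_I^N(v)$ gives no dispersive information about $F_M$ at frequencies above $M^a$. At those frequencies, the complex-linear part of $F_M$ does not change the $L^2$-norm, and the antilinear part is non-resonant. Set
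\[
\X=\|w\|_{L^\infty_IL^2},\quad\Y=\|\wt w\|_{A(I;H^{-\eps})},\quad\D=\|\partial_t\wt w\|_{Y^q(I;H^{-\eps})},\quad\mathfrak f=N^\eps\|\wt f\|_{Y^q(I;L^2)}.
\]
These are finite by Lemma \ref{LEM:spaces}. By \eqref{DN}, it suffices to estimate the contributions of $\pi_{N'}F_M\pi_{N'}$, $M\le N'$, with bounds summable in $M$. We have
\[
D\N(v)w=\Big(2(|v|^2-\|v\|_{L^2}^2)w-2v\int\bar vw\Big)+\Big(v^2\bar w-2v\int v\bar w\Big).
\]
The first bracket is Hermitian and the second is antilinear in $w$. The operator $F_M$ changes the modulus of a frequency by at most $2M$. By Bernstein's inequality,
\begin{equation}\label{ptwise}
\|F_M(v(t))\|_{L^2\to L^2}\les M^6\K .
\end{equation}

\case{Step 1:} regularity in time.
Let $L=\min(M^a,N')$, and write $\pi_{N'}F_M\pi_{N'}=G_M+G'_M$ with $G_M=\pi_LF_M\pi_L$. The output frequencies of $G_M'$ satisfy $\jb n\gtrsim M^a$. Therefore
\[
\|G'_Mw\|_{H^{-\eps}}\les M^{6-a\eps}\K\X\le M^{-1}\K\X .
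\]

The operator $G_M$ has $O((1+\log M)^2)$ nonzero dyadic blocks. In each block, the ratio of the two frequencies is between $cM^{-1}$ and $CM$. Passing from $L^2$ to $H^{-\eps}$ thus costs at most $O(M^{2\eps})$. We use the definition of $\K$, the bound \eqref{ptwise} and Lemma \ref{LEM:spaces}(i),(ii). Since $\dl(1-\frac2q)-\frac{12}q\ge\frac34\dl$, we obtain
\[
\|\wt G_M\wt w\|_{Y^q(I;H^{-\eps})}\les M^{2\eps-3\dl/4}\K\Y\le M^{-\dl/2}\K\Y .
\]
Summing over $M$ gives $\D\les\K(\X+\Y)+\mathfrak f$. By Lemma \ref{LEM:spaces}(iii), we also have $\Y\les\X+|I|^{1/q}\D$. For $c_0$ small, it follows that
\begin{equation}\label{YD}
\Y\les\X+\mathfrak f,\qquad\D\les\K(\X+\mathfrak f).
\end{equation}

\case{Step 2:} the $L^2$-norm.
Let $J_M=\frac12(F_M+iF_Mi)$ be the antilinear part of $F_M$. The Hermitian part does not contribute to $\partial_t\|w\|_{L^2}^2$. By Lemma \ref{LEM:spaces}, the source contributes $O(\mathfrak f\Y)$ to $\|w(t)\|_{L^2}^2-\|w(t_0)\|_{L^2}^2$. It remains to bound
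\[
\int_{t_0}^t\jb{iJ_M\pi_{N'}w,\pi_{N'}w}\,dt'.
\]

Consider first the part where both frequencies of $w$ are at most $M^b$. Since $b\le a$, the definition of $\K$ applies. Returning from $H^{-\eps}$ to $L^2$ costs $M^{2b\eps}=M^{\dl/4}$. As in Step 1, Lemma \ref{LEM:spaces} bounds this part by $C|I|^{1/q}M^{-\dl/2}\K\Y^2$.

In the remaining part, the rank-one term of $J_M$ is absent, and the two frequencies are comparable to some $L>M^b$. The piece at scale $L$ is at most the modulus of
\[
\int_{t_0}^t\sum_{\jb n,\jb{n'}\sim L}e^{it'(\om_n+\om_{n'})}\ft V(t',n+n')\,\overline{\ft{\wt w}(t',n)}\;\overline{\ft{\wt w}(t',n')}\,dt',
\]
where $V=(\pi_Mv)^2-(\pi_{M/2}v)^2$ and the sum runs over a fixed set of pairs. We have $\|\ft V\|_{C^{1/4}(I;\ell^1)}\les M^6\K$. By Lemma \ref{LEM:spaces}(iii), the $C^{1/q}(I;H^{-\eps})$-seminorm of $\wt w$ is $O(\D)$.

Cut the time integral into $O(|I|/\ell)$ intervals of length at most $\ell=\min(|I|,L^{-1})$, and freeze $V$ and $\wt w$ on each of them. On each interval, the integral of the exponential is $O(\min(\ell,L^{-\be}))$. By Schur's test, the piece is bounded by
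\[
CM^6L^{2\eps}\K\Y(\Y+\D)\Big(\frac{|I|}\ell\min(\ell,L^{-\be})+|I|\ell^{1/q}\Big)\les|I|^{1/2}M^6L^{-1/(2q)}\K\Y(\Y+\D).
\]
Here we used $\be>\frac32$, $q\ge4$ and $2\eps\le\frac1{2q}$. Since $b=14q$, this is summable over $L>M^b$, and then over $M$.

We combine these bounds with \eqref{YD} and with $|I|^{1/2}\K^2\le c_0^2$. This gives
\[
\X^2\le\|w(t_0)\|_{L^2}^2+Cc_0(\X+\mathfrak f)^2+C\mathfrak f(\X+\mathfrak f).
\]
For $c_0$ small, Lemma \ref{LEM:energy} follows. \qed

\section{Multilinear estimates along the nonlinear flow}\label{SEC:comp}

In this section, we prove Proposition \ref{PROP:key}. Only frequencies up to $N$ are involved. We therefore let $v$ be the solution of \eqref{interp} in $E_N$, with data $\phi$ distributed according to the marginal of $\nu_{N,\ta}$. This marginal has density proportional to $e^{-\mathcal H}$, where
\[
\mathcal H(v)=\jb{\om v,v}+W_{N,\ta}(v)+2m_N(v)^2 .
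\]
By \eqref{zeta},
\begin{equation}\label{score}
v=\tfrac12\om^{-1}\nabla\mathcal H(v)-\zeta(v).
\end{equation}
We let $z_j(t)=S(t)\pi_N\phi_j$, $j=1,2,3$, where the $\phi_j$ have law $\mu$ and are independent of each other and of $\phi$. Note that $\|P_Mz_j(t)\|_{L^\infty}\prec M^{\ka/2}$.

For $N\ge M_1\ge M_2\ge M_3$, we consider two types of real-multilinear maps:
\begin{align*}
\text{(I)}\quad&Q_t(y_1,y_2)=\Big(w\mapsto S(-t)\pi_N\N^\circ\{P_{M_1}y_1,P_{M_2}y_2,S(t)w\}\Big),\quad\text{an operator on }E_N,\\
\text{(II)}\quad&Q_t(y_1,y_2,y_3)=S(-t)\pi_N\N^\circ\{P_{M_1}y_1,P_{M_2}y_2,P_{M_3}y_3\}\in E_N .
\end{align*}
Each input $y_j$ will be $v(t)$, $z_j(t)$ or $\zeta(v(t))$. We denote the list of inputs by $y$.

Let $|I|\le1$ and $B\ge N^{-1}$. To prove that $[Q(y)]_I\prec B$, it suffices to prove that $\|\int_JcQ_t(y)dt\|\prec B$, uniformly in $c\in\mathcal C$ and $J\subset I$. Indeed, conservation of mass gives $\|Q_t(y)\|_{C^1_I}\prec N^C$ for some $C$. So cosines of frequency larger than $N^{C+2}$ are handled by an integration by parts, and the other pairs $(c,J)$ can be approximated by a net of cardinality $N^{O(1)}$.

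\subsection{Estimates with Gaussian inputs}
We start with a deterministic square function estimate. Let $e_k=e^{ik\cdot x}$.

\begin{lemma}\label{LEM:sq}
For $|J|\le1$ and $c\in\mathcal C$,
\[
\sum_{|k|\le M}\Big\|\int_Jc(t)S(-t)\N^\circ\{S(t)e_k,y,y'\}dt\Big\|_{L^2}^2\les M^{1+\ka}\int_J\|y\|_{L^\infty}^2\|y'\|_{L^2}^2dt .
\]
\end{lemma}

\begin{proof}
Let $p_1=\pm k$, let $p_4$ be the signed output frequency, and put $r=p_1+p_4$. If these two slots have opposite signs, then only $r\ne0$ occurs. Fix $(p_1,p_4)$. The sum over the other two frequencies is a Fourier coefficient $b_r(t)$ of the product of $y$ and $y'$, each possibly conjugated, minus at most two paired terms.

Each paired term is a product of a Fourier coefficient of $y$ and a Fourier coefficient of $y'$, one at $\pm p_1$ and the other at $\pm p_4$. These terms contribute $O(\int_J\|y\|_{L^2}^2\|y'\|_{L^2}^2dt)$ in total.

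For fixed $r$, Lemma \ref{LEM:two} shows that a unit interval contains $O(M^{1+\ka})$ of the numbers $\om(p_1)\pm\om(r-p_1)$. By (G4), the main terms contribute $\les M^{1+\ka}\sum_r\|b_r\|_{L^2_J}^2$. We conclude by Plancherel's theorem.
\end{proof}

\begin{lemma}\label{LEM:base}
Let $|I|\le1$. Suppose that either all inputs are Gaussian, that is, $y_j=z_j$ for all $j$, or there is an index $j_0$ such that
\[
y_j=z_j\ \ (j<j_0),\qquad y_{j_0}=\zeta(v),\qquad y_j\in\{v,z_j\}\ \ (j>j_0).
\]
Then $[Q(y)]_I\prec M_1^{-\dl_0}$.
\end{lemma}

\begin{proof}
Let $X=\int_JcQ_t(y)dt$, and let $\tau$ be the frequency of $c$. For $\Omega\in\R$,
\begin{equation}\label{osc}
\Big|\int_Jc(t)e^{it\Omega}dt\Big|\les\jb{\Omega-\tau}^{-1}+\jb{\Omega+\tau}^{-1}.
\end{equation}
We use Proposition \ref{PROP:meas}(iii) freely, together with Minkowski's inequality in time.

\case{Case 1:} $j_0=1$.
By \eqref{crude}, for both types,
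\[
\|X\|\prec M_1^{3\ka/2-\be}M_1^\ka=M_1^{7\ka/2-2}\le M_1^{\ka-1/2}.
\]

\case{Case 2:} $j_0=2$.
Condition on all the randomness except $z_1$. Then $X$ is a Gaussian series whose coefficients have variance $O(M_1^{-\be})$. Note that $M_1^{-\be}M_1^{1+\ka}=M_1^{-2\dl_0}$.

For type (II), Lemma \ref{LEM:sq} and (G1) give
\[
\|X\|\prec M_1^{-\dl_0}M_2^{3\ka/2-\be}M_3^{\ka/2}\le M_1^{-\dl_0}.
\]
For type (I), we use (G3). Lemma \ref{LEM:sq} with $y'=S(t)w$ bounds $\sum_k\|A_kw\|^2$. By the symmetry of the four slots, the adjoints $A_k^*$ have the same form and obey the same bound. Hence $\|X\|\prec M_1^{-\dl_0}M_2^{3\ka/2-\be}\le M_1^{-\dl_0}$.

\case{Case 3:} $j_0=3$, for type (II).
Condition on $\phi$, and compute the second moment in $z_1,z_2$. For each fixed frequency of $y_3$, we apply (G4) and \eqref{three}. This gives
\[
\E_{z_1,z_2}\|X\|^2\les M_1^{-2\dl_0}\|P_{M_3}\zeta(v)\|_{L^2_JL^2_x}^2 ,
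\]
and we conclude by (G1).

\case{Case 4:} Gaussian inputs, type (I).
The operator $X$ is either complex-linear or antilinear. We apply \eqref{NCK2} to its matrix. The tensor $h$ is supported on unpaired quadruples, and it is bounded by $C(M_1M_2)^{-\be/2}$ times the right-hand side of \eqref{osc}.

Three frequencies determine the fourth. So the first two norms in \eqref{NCK2} are suprema of $\ell^2$-sums with $p_3$ or $p_4$ fixed, and they are $O(M_1^{-\dl_0})$ by \eqref{three}.

For the other two norms, the operator is block diagonal in $r=p_1+p_3$ or $r=p_1+p_4$. In each block, Lemma \ref{LEM:two} shows that the sum of \eqref{osc} over $p_j$ is $O(M_j^{1+\ka}\log N)$, for $j=1,2$. By Schur's test, the norm is $\les(M_1M_2)^{(1+\ka-\be)/2}\log N=(M_1M_2)^{-\dl_0}\log N$.

\case{Case 5:} Gaussian inputs, type (II).
Decompose the output frequency dyadically, and arrange the four scales as $L_1\ge L_2\ge L_3\ge L_4$. Then $L_1\sim L_2\sim M_1$ and $M_1M_2M_3\gtrsim L_1L_3L_4$. By \eqref{osc} and Lemma \ref{LEM:four}, $\E\|X\|^2\les M_1^{\eps'-2\dl_0}$ for every $\eps'>0$. We conclude by (G1).
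\end{proof}

\subsection{The comparison principle}
Let $U(t)$ be the derivative of the map $\phi\mapsto v(t)$ on $E_N$, and put $\wt U(t)=S(-t)U(t)$. For $0<\gamma\le1$, let $I_\gamma=[0,N^{-\gamma}]$. We consider the following hypothesis.

\medskip\noindent
$\mathbf H(\gamma)$: \emph{there is $0<\gamma'\le1$ such that $[\wt{D\N_{N,\ta}(v)}]_{I_\gamma}\le N^{-\gamma'}$ with overwhelming probability, uniformly in $\ta$.}

\begin{lemma}\label{LEM:cutoff}
Assume $\mathbf H(\gamma)$, and let $N$ be large. There is an $N^{10}$-Lipschitz function $\chi:E_N\to[0,1]$ such that $\chi=1$ with overwhelming probability, and such that
\[
\|\phi\|_{L^2}\le2N,\qquad\|\wt U\|_{A(I_\gamma)}\le2\qquad\text{on the support of }\chi .
\]
\end{lemma}

\begin{proof}
Write $I=I_\gamma$ and $F=D\N_{N,\ta}(v)$. For $j=1,2$, let $\mathcal G_j$ be the closed set where $\|\phi\|_{L^2}\le jN$ and $[\wt F]_I\le jN^{-\gamma'}$. We have $\wt U(t)=\mathrm{Id}-i\int_0^t\wt F\wt U$. On $\mathcal G_2$, the Hilbert-Schmidt norm of $F(t)$ is $O(N^5)$. By Lemma \ref{LEM:spaces}, with any exponent $q'\geq2$,
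\[
\|\wt U\|_{A(I)}\le1+C_{q'}N^{-\gamma'(1-2/q')+10/q'}\|\wt U\|_{A(I)}.
\]
Choosing $q'$ large, we obtain $\|\wt U\|_{A(I)}\le2$ on $\mathcal G_2$.

Now move along a segment of length at most $N^{-10}$ that starts in $\mathcal G_1$. As long as we stay in $\mathcal G_2$, the solution changes by at most $2N^{-10}$ in $L^\infty_IL^2$. So $F$ changes by $O(N^{-7})$ in operator norm. By continuity, the whole segment lies in $\mathcal G_2$. We may thus take $\chi=\big(1-N^{10}\operatorname{dist}(\phi,\mathcal G_1)\big)_+$.
\end{proof}

\begin{proposition}\label{PROP:comp}
Assume $\mathbf H(\gamma)$, and let $I=I_\gamma$ and $B\ge N^{-1}$. Let $y$ be a list with $y_j\in\{v,z_j\}$ for all $j$. Suppose that $\mathcal J=\{j:y_j=v\}$ is nonempty, and let $j_0=\min\mathcal J$. For $j\in\mathcal J$, let $y^{(j)}$ be the list obtained by replacing $y_j$ with $z_j$. Let $y^\zeta$ be the list obtained by replacing $y_{j_0}$ with $\zeta(v)$. If
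\[
[Q(y^\zeta)]_I\prec B\qquad\text{and}\qquad[Q(y^{(j)})]_I\prec B\quad\text{for all }j\in\mathcal J,
\]
then $[Q(y)]_I\prec B$.
\end{proposition}

\begin{proof}
Fix $c\in\mathcal C$ and $J\subset I$. Put $X=\int_JcQ_t(y)dt$ and $X_\zeta=\int_JcQ_t(y^\zeta)dt$. We regard these as real matrices, with one column for type (II). For an even integer $p\ge4$, let $|X|_p$ be the Schatten norm, and let
\[
\Psi(X)=|X|_p^p=\operatorname{tr}(X^TX)^{p/2}.
\]
Then $\|X\|\le|X|_p\les N^{2/p}\|X\|$ and $D\Psi(X)X=p\Psi(X)$. By H\"older's inequality for Schatten norms,
\begin{equation}\label{Psi}
|D\Psi(X)X_1|\le p|X|_p^{p-1}|X_1|_p,\qquad|D^2\Psi(X)(X_1,X_2)|\le p^2|X|_p^{p-2}|X_1|_p|X_2|_p .
\end{equation}
We write $Q_t^j(x)$ for $Q_t(y)$ with the $j$-th input replaced by $x$. Let $\xi$ be a standard Gaussian vector in the real space $E_N$, independent of everything else.

\case{Step 1:} integration by parts.
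Freeze the $z_j$. Let $\Lambda(\phi)=\chi(\phi)D\Psi(X(\phi))$, a compactly supported Lipschitz function with values in linear forms. By \eqref{score},
\[
X+X_\zeta=\frac12\int_Jc(t)\sum_i\partial_i\mathcal H(v(t))\,Q_t^{j_0}(\om^{-1}f_i)\,dt .
\]
Here $(f_i)$ is the real orthonormal basis $\{e_n,ie_n\}_{|n|\le N}$ of $E_N$, and $\partial_i$ is the derivative along $f_i$.

Fix $t$, apply $\Lambda(\phi)$ to the integrand, and take the expectation. We change variables from $\phi$ to $v(t)$. The latter also has density proportional to $e^{-\mathcal H}$, so we may integrate by parts in $v(t)$.

The terms where $\partial_i$ falls on another input $y_j=v(t)$ of $Q_t^{j_0}$ sum to zero over $i$. Indeed, such a term has $\om^{-1}f_i$ in slot $j_0$ and $f_i$ in slot $j$. If the two slots have opposite signs, it vanishes because $\N^\circ$ contains no pairings. If they have the same sign, the contributions of $e_n$ and $ie_n$ cancel.

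When $\partial_i$ falls on $\Lambda(\phi)$, it produces $D\Lambda(\phi)[U(t)^{-1}f_i]$. Moreover,
\[
\sum_iD\Lambda[U(t)^{-1}f_i]\,Q_t^{j_0}(\om^{-1}f_i)=\E_\xi\Big(D\Lambda[\xi]\,Q_t^{j_0}\big(\om^{-1}U(t)^{-T}\xi\big)\Big).
\]
The flow is symplectic, so $U(t)^{-T}\xi=iU(t)(-i\xi)$. Define
\[
X_1=\sum_{j\in\mathcal J}\int_Jc(t)Q_t^j(U(t)\xi)dt,\qquad X_2=\frac12\int_Jc(t)Q_t^{j_0}\big(\om^{-1}iU(t)(-i\xi)\big)dt .
\]
Then $X_1$ is the derivative of $X$ with respect to $\phi$ in the direction $\xi$. Integrating in $t$ and then in the $z_j$, we arrive at the identity
\begin{equation}\label{stein}
p\,\E[\chi\Psi(X)]=\E\big[\chi D^2\Psi(X)(X_1,X_2)\big]+\E\big[D\chi[\xi]\,D\Psi(X)X_2\big]-\E\big[\chi D\Psi(X)X_\zeta\big].
\end{equation}

\case{Step 2:} removing the linearized flow.
Put
\[
\mathcal B=\max_{j\in\mathcal J}\big(\E_{z_j}[Q(y^{(j)})]_I^2\big)^{1/2}.
\]
By hypothesis and Jensen's inequality, $\mathcal B\prec B$. Fix $\phi$ in the support of $\chi$. By Lemma \ref{LEM:cutoff},
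\[
U(t)=S(t)\int c_\lambda(t)U_\lambda\,d\lambda,\qquad c_\lambda\in\mathcal C,\qquad\int\|U_\lambda\|d\lambda\le3 .
\]
The real-linear operators $U_\lambda$ depend on $\phi$, but not on $t$ or $\xi$. The real scalar $c_\lambda(t)$ can be taken out of $Q_t^j$, and $cc_\lambda$ is an average of two elements of $\mathcal C$.

The covariance of $P_{M_j}U_\lambda\xi$ is at most $CM_j^\be\|U_\lambda\|^2$ times that of $P_{M_j}\phi_j$. Likewise, the covariance of $P_{M_{j_0}}\om^{-1}iU_\lambda(-i\xi)$ is at most $CM_{j_0}^{-\be}\|U_\lambda\|^2$ times that of $P_{M_{j_0}}\phi_{j_0}$. Note also that $\om^{-1}i$ commutes with $S(t)$, and that $M_j\le M_{j_0}$ for $j\in\mathcal J$. By Minkowski's inequality and (G2),
\begin{equation}\label{X12}
\big(\E_\xi\|X_1\|^2\big)^{1/2}\les M_{j_0}^{\be/2}\mathcal B,\qquad\big(\E_\xi\|X_2\|^2\big)^{1/2}\les M_{j_0}^{-\be/2}\mathcal B .
\end{equation}
The powers of $M_{j_0}$ cancel in the product. This is the reason for integrating by parts in the factor of highest frequency.

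\case{Step 3:} conclusion.
The gradient of $\chi$ vanishes almost everywhere on $\{\chi=1\}$. All the factors in the second term on the right of \eqref{stein} have moments bounded by powers of $N$. That term is therefore $O_{p,A}(N^{-A})$ for every $A$, and so is $\E[(1-\chi)\Psi(X)]$. By \eqref{Psi}, \eqref{stein} and \eqref{X12},
\[
\E\big[\chi|X|_p^p\big]\les_pN^{4/p}\,\E\big[\chi|X|_p^{p-2}\mathcal B^2\big]+N^{2/p}\,\E\big[\chi|X|_p^{p-1}\|X_\zeta\|\big]+O_{p,A}(N^{-A}).
\]
Young's inequality now gives $\E\|X\|^p\les_pN^2\,\E[\mathcal B^p+\|X_\zeta\|^p]+O_{p,A}(N^{-A})$. Since $p$ is arbitrarily large, $\|X\|\prec B$, uniformly in $c$ and $J$. This proves the proposition.
\end{proof}

\subsection{Proof of Proposition \ref{PROP:key}}
Assume $\mathbf H(\gamma)$, and let $I=I_\gamma$. We apply Proposition \ref{PROP:comp} inductively on the number of inputs equal to $v$. Lemma \ref{LEM:base} covers the all-Gaussian list and all the lists $y^\zeta$. We obtain
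\[
[Q(v,\dots,v)]_I\prec M_1^{-\dl_0}.
\]

The operator $\pi_N\wt{F_M(v)}\pi_N$ is a sum of $O(\log N)$ expressions of type (I) with $M_1=M$, plus a term coming from $\N^{\rm d}$. The norm of the latter is $\prec M^{-\be}$. Next,
\[
(\N_N-\N_{N/2})(v)=\pi_N\big(\N(\pi_Nv)-\N(\pi_{N/2}v)\big)+P_N\N(\pi_{N/2}v).
\]
Thus $\wt f$ is a sum of $O((\log N)^3)$ projections of expressions of type (II) with $M_1\gtrsim N$, plus a term coming from $\N^{\rm d}$. The norm of the latter is $\prec N^{1-3\be/2}$. Therefore, $\mathbf H(\gamma)$ implies
\begin{equation}\label{window}
[\pi_N\wt{F_M(v)}\pi_N]_{I_\gamma}\prec M^{-\dl_0},\qquad[\wt f\,]_{I_\gamma}\prec N^{-\dl_0}.
\end{equation}

On the other hand, \eqref{crude} and Proposition \ref{PROP:meas}(iii) give, with no hypothesis,
\begin{equation}\label{trivial}
[\pi_N\wt{F_M(v)}\pi_N]_{I_\gamma}\prec N^{-\gamma}M^\ka .
\end{equation}
Since $\ka<1$, this and \eqref{DN} prove $\mathbf H(1)$.

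Suppose that $\mathbf H(\gamma)$ holds. As $2\ka+2\dl_0=1$, the smaller of the two bounds in \eqref{window} and \eqref{trivial} is at most
\[
(M^{-\dl_0})^{2\ka}(N^{-\gamma}M^\ka)^{2\dl_0}=N^{-2\gamma\dl_0}.
\]
By \eqref{DN}, $[\wt{D\N_{N,\ta}(v)}]_{I_\gamma}\prec N^{-2\gamma\dl_0}$. By stationarity, the same bound holds on every translate of $I_\gamma$. The interval $I_{\gamma(1-\dl_0)}$ is covered by $O(N^{\gamma\dl_0})$ such translates. Hence
\[
[\wt{D\N_{N,\ta}(v)}]_{I_{\gamma(1-\dl_0)}}\prec N^{-\gamma\dl_0},
\]
and $\mathbf H(\gamma(1-\dl_0))$ follows.

By induction, \eqref{window} holds for arbitrarily small $\gamma>0$. We cover $[0,T_0]$ by $O(N^\gamma)$ translates of $I_\gamma$ and use stationarity again. This proves Proposition \ref{PROP:key}. \qed

\section{Uniform $L^p$-integrability of the densities}\label{SEC:Lp}

In this section, we prove Proposition \ref{PROP:meas}. For real-valued fields, the construction of the Gibbs measure in this range is due to Forcella and Pocovnicu \cite{FP}. We include the short argument for complex fields, following the variational method of Barashkov and Gubinelli \cite{BG}.

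\subsection{Moment bounds}
Since $\frac32<\be<2$, the two-fold and three-fold convolutions of $\jb\cdot^{-\be}$ on $\Z^2$ are $O(\jb n^{2-2\be})$ and $O(\jb n^{4-3\be})$, respectively. Under $\mu$, the Wick monomials of degree $j\le3$ in $\pi_N\phi$ and its conjugate are stationary in $x$. It follows that their projections $P_M$ have pointwise variance $O(M^{j\ka})$. The same holds for $\N_N(\phi)$, with $j=3$. Similarly, for $N'\ge N$,
\[
\E|m_{N'}-m_N|^2\les N^{2-2\be},\quad\E|R_{N'}-R_N|^2\les N^{6-4\be},\quad\E\|\mathcal F_{N'}-\mathcal F_N\|_{H^{-1}}^2\les N^{-c}.
\]
The last bound uses $3\ka<2$. Together with (G1), this proves part (i).

By (G1) and Bernstein's inequality, the first three bounds in (iii) hold for $\phi$ under $\mu$. Also, $\om\phi+\N_{N,\ta}(\phi)$ has uniformly bounded moments in $H^{-2}$, because $\be<2$. Once (ii) is known, these bounds pass to $\nu_{N,\ta}$ by the Cauchy-Schwarz inequality, and to all times by invariance. The H\"older bound in (iii) follows from the resulting bound on $\partial_tv$ in $L^2([0,T_0];H^{-2})$.

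\subsection{Uniform exponential integrability}
We first show that, for each finite $p\ge1$,
\begin{equation}\label{expR}
\sup_N\E_\mu e^{-pR_N}<\infty .
\end{equation}
Let $Y=\pi_N\om^{-1/2}B(1)$, where $B$ is a cylindrical Brownian motion normalized so that $Y$ has the law of $\pi_N\phi$. The function $R_N$ is a polynomial that is bounded below. The Bou\'e-Dupuis formula \cite{BD,Ust} expresses $-\log\E e^{-pR_N(Y)}$ as an infimum over adapted drifts. It shows that, for some $c>0$ independent of $N$,
\[
-\log\E e^{-pR_N(Y)}\ge\inf_\Theta\E\Big[pR_N(Y+\Theta)+c\|\Theta\|_{H^\al}^2\Big],
\]
where $\Theta$ ranges over the $E_N$-valued random shifts generated by these drifts. We expand:
\begin{align*}
R_N(Y+\Theta)=R_N(Y)+\frac12\|\Theta\|_{L^4}^4+\operatorname{Re}\int_{\T^2}\Big(&2\,\wick{|Y|^2Y}\,\overline\Theta+2\,\wick{|Y|^2}\,|\Theta|^2\\
&+Y^2\overline\Theta{}^2+2Y|\Theta|^2\overline\Theta\Big)dx .
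\end{align*}
The first term has mean zero. By the moment bounds above and $\ka<\frac12$, the Wick monomials of degrees $3$, $2$ and $1$ have uniformly bounded moments in $H^{-\al}$, $B^{-1/2}_{\infty,\infty}$ and $B^{-1/4}_{\infty,\infty}$, respectively. Since $\al>\frac34$, the characterization of Besov norms by differences and interpolation give
\begin{align*}
\|\Theta^2\|_{B^{1/2}_{1,1}}+\||\Theta|^2\|_{B^{1/2}_{1,1}}&\les\|\Theta\|_{H^\al}\|\Theta\|_{L^4},\\
\||\Theta|^2\Theta\|_{B^{1/4}_{1,1}}&\les\|\Theta\|_{H^{\al/2}}\|\Theta\|_{L^4}^2\les\|\Theta\|_{H^\al}^{1/2}\|\Theta\|_{L^4}^{5/2}.
\end{align*}
We have $\frac12+\frac14<1$ and $\frac14+\frac58<1$. By duality and Young's inequality, the mixed terms are therefore absorbed by $\frac p2\|\Theta\|_{L^4}^4+c\|\Theta\|_{H^\al}^2$, up to a random variable with bounded mean. This proves \eqref{expR}.

We turn to $\nu_{N,\ta}$. For $K\in\{N/2,N\}$, and with $x_-=\max(-x,0)$,
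\[
-W_K-2m_N^2=-R_K+m_K^2-2m_N^2\le-R_K+(m_K)_-^2+2(m_N-m_K)_-^2 .
\]
Each of $m_K$ and $m_N-m_K$ has the form $\mathfrak m=\sum_{n\in\mathcal S}\om_n^{-1}(|g_n|^2-1)$ for a finite set $\mathcal S$. For $x\ge0$, we have $x-\log(1+x)\le x^{3/2}$, and $\sum\om_n^{-3/2}<\infty$. Hence $\E e^{-\lambda\mathfrak m}\le e^{C\lambda^{3/2}}$ for $\lambda\ge0$, and so $\mu(\mathfrak m<-t)\le e^{-ct^3}$, uniformly in $\mathcal S$. By \eqref{expR} and H\"older's inequality, $e^{-W_{N,\ta}-2m_N^2}$ is uniformly bounded in every $L^p(\mu)$.

The normalizing constants are bounded below by Jensen's inequality. This gives the $L^2$-bounds in (ii) and, by Fatou's lemma, the same bounds for $\rho$ and $\nu$. Convergence of $\rho_N$ in total variation follows from (i) and uniform integrability.

Finally, (i) shows that $W_{N,\ta}+2m_N^2$ and $R+m^2$ differ by at most one outside a set of $\mu$-measure $O_A(N^{-A})$. The densities of $\nu_{N,\ta}$ and $\nu$ are comparable off this set. By the $L^2$-bounds, the set has measure $O_A(N^{-A/2})$ under both $\nu_{N,\ta}$ and $\nu$. This proves \eqref{compare} and completes the proof of Proposition \ref{PROP:meas}. \qed

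\end{document}
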